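\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\ep}{\varepsilon}
\newcommand{\tY}{\widetilde Y}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\tri}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\allowdisplaybreaks

\begin{document}
\title{From the quantum Boltzmann equation of bosons\\ to Landau's two-fluid equations}
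\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the spatially inhomogeneous quantum Boltzmann equation for the excitations of a Bose--Einstein condensate at low temperature, coupled to the motion of the condensate through the full Bogoliubov dispersion law. We prove that its hydrodynamic limit is Landau's two-fluid model of superfluidity. Every smooth, thermodynamically stable solution of the two-fluid equations on $[0,T]\times\TT^3$ is the limit, on the whole interval $[0,T]$, of classical nonnegative solutions of the kinetic system. No symmetry, smallness or analyticity is assumed, and neither the collision kernel nor the coupling is regularized.
\end{abstract}

\section{Introduction}

A superfluid at positive temperature moves with two velocities. In Landau's theory of 1941 \cite{Landau}, an irrotational superfluid component flows through a normal component, which carries all the entropy. Besides ordinary sound, such a fluid supports a temperature wave, called second sound. Landau identified the normal component with a gas of elementary excitations. The kinetic theory of this gas was developed by Khalatnikov \cite{Kh} and, for dilute Bose gases, by Kirkpatrick and Dorfman \cite{KD}; see also \cite{GNZ}. One of its main purposes is to explain the two-fluid equations as the limit of frequent collisions. The present paper proves this limit.

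\bigskip

We first recall the kinetic model, in units in which the physical constants equal one. Let $n(t,x)$ be the total density of the gas and $v(t,x)$ the velocity of the condensate, with $x\in\TT^3$, and write $U=(n,v)$. An excitation of momentum $p\in\RR^3$ has the Doppler-shifted Bogoliubov energy
\[
H=H_U=\omega(p,n)+v\cdot p,\qquad \omega(p,n)=|p|\sqrt{n+|p|^2}.
\]
The density $f(t,x,p)$ of the excitations and the fields $n,v$ solve
\begin{equation}\label{K}
\begin{aligned}
&\partial_tf+\nabla_pH\cdot\nabla_xf-\nabla_xH\cdot\nabla_pf=\frac1\ep\,\mathcal C_{12}[f],\\
&\partial_tn+\dv\Big(nv+\int pf\,dp\Big)=0,\\
&\partial_tv+\nabla\Big(\frac{|v|^2}2+n+\int\partial_n\omega\,f\,dp\Big)=0,\qquad\curl v=0,
\end{aligned}
\end{equation}
where $\ep$ is the Knudsen number. This is Khalatnikov's system \cite{Kh} for the Bogoliubov spectrum. For $f=0$, its last two equations are the Gross--Pitaevskii equation at scales much larger than the healing length. The collision operator is
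\begin{equation}\label{C12}
\begin{aligned}
\mathcal C_{12}[f](p)&=\kappa_0(n)\iint\big(\mathcal R_{p,p_1,p_2}-2\mathcal R_{p_2,p,p_1}\big)\,dp_1dp_2,\\
\mathcal R_{p,p_1,p_2}&=|p||p_1||p_2|\,\delta(p-p_1-p_2)\,\delta(\omega-\omega_1-\omega_2)\big(f_1f_2-(1+f_1+f_2)f\big).
\end{aligned}
\end{equation}
Here $f_i=f(p_i)$, $\omega_i=\omega(p_i,n)$, and $\kappa_0$ is any smooth positive function. The factor $|p||p_1||p_2|$ is the usual low temperature transition probability (the case $\rho=1$ of \cite{NT}).

The operator $\mathcal C_{12}$ vanishes on the Bose--Einstein distributions
\begin{equation}\label{BE}
M=\frac1{e^\phi-1},\qquad\phi=\frac{\omega(p,n)-w\cdot p}{\Theta},\qquad w=u-v,
\end{equation}
with temperature $\Theta>0$ and normal velocity $u$. Their free energy is
\[
\Psi(n,\Theta,w)=\Theta\int\log(1-e^{-\phi})\,dp .
\]
It defines the entropy, the normal and superfluid densities, the chemical potential and the pressure:
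\begin{gather*}
\mathsf s=-\partial_\Theta\Psi,\qquad\rho_nw=-\nabla_w\Psi,\qquad\rho_s=n-\rho_n,\\
\mu_c=n+\partial_n\Psi,\qquad\mathsf p=n\mu_c-\tfrac12n^2-\Psi .
\end{gather*}
With $\mathbf j=\rho_sv+\rho_nu$, {\em Landau's two-fluid equations} are
\begin{equation}\label{TF}
\begin{aligned}
&\partial_tn+\dv\mathbf j=0,&&\partial_tv+\nabla\big(\tfrac12|v|^2+\mu_c\big)=0,\quad\curl v=0,\\
&\partial_t\mathsf s+\dv(\mathsf su)=0,\quad&&\partial_t\mathbf j+\dv(\rho_sv\otimes v+\rho_nu\otimes u)+\nabla\mathsf p=0 .
\end{aligned}
\end{equation}
We call a state $(n,v,\Theta,u)$ with $n,\Theta>0$ {\em stable} if
\begin{equation}\label{stable}
|u-v|<\sqrt n\quad\text{and}\quad\partial_U^2\mathcal F>0,\qquad
\mathcal F:=\tfrac12n|u-v|^2+\tfrac12n^2+\Psi(n,\Theta,u-v).
\end{equation}
The first condition is Landau's criterion for superfluidity. The second is thermodynamic stability (cf.\ \cite{AM}). For fixed $n$ and $w$, it follows from the first when $\Theta$ is small, since $\partial_U^2\Psi\to0$ as $\Theta\to0$.

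\bigskip

Most of the mathematical work on $\mathcal C_{12}$ concerns spatially homogeneous solutions. The Cauchy problem for radial data is treated in \cite{AGT,ST}, and Gaussian lower bounds in \cite{NT}, where the energy surfaces of the full Bogoliubov law are analyzed. For relaxation to equilibrium in linearized or related three-wave models, see \cite{ET,StT}. Arkeryd and Nouri \cite{AN} solve a space-dependent model with a truncated kernel near a constant equilibrium. Two-fluid systems are obtained from kinetic models by formal expansions in \cite{Kh,KD,GNZ,Al,JT}. We know of no earlier proof of such a limit, nor of an existence theorem for \eqref{K}, even for fixed $\ep$.

Our result is the following. By a classical solution we mean that $U$ is $C^1$, $f$ is $C^1$ for $p\ne0$, and all integrals in \eqref{K} converge absolutely.

\begin{theorem}\label{main}
Let $(\bar n,\bar v,\Theta,u)$ be a $C^\infty$ solution of \eqref{TF} on $[0,T]\times\TT^3$ whose values are stable states, and let $\bar M(t,x,p)$ be the corresponding distribution \eqref{BE}. There are positive constants $\ep_0,c_0,C$ with the following property. For $0<\ep\le\ep_0$, the system \eqref{K}--\eqref{C12} with initial data $(\bar M,\bar n,\bar v)|_{t=0}$ has a classical solution $(f^\ep,n^\ep,v^\ep)$ on $[0,T]$ with $f^\ep\ge0$, and for all $t\in[0,T]$, $x\in\TT^3$ and $p\neq0$,
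\begin{gather}
\|n^\ep(t)-\bar n(t)\|_{H^{10}(\TT^3)}+\|v^\ep(t)-\bar v(t)\|_{H^{10}(\TT^3)}\le C\ep,\label{main1}\\
|f^\ep(t,x,p)-\bar M(t,x,p)|\le C\,\frac{\ep}{\ep+|p|}\,\frac{e^{-c_0|p|^2}}{|p|}.\label{main2}
\end{gather}
\end{theorem}

\begin{remark}
The system \eqref{TF} is symmetrizable at stable states (Remark \ref{sym}). Hence the theorem applies to all smooth stable initial data with $\curl v=0$, for as long as the two-fluid solution stays smooth and stable.
\end{remark}

\begin{remark}
The proof uses the growth of the kernel $|p||p_1||p_2|$ at large momenta. We do not treat the exact Bogoliubov scattering amplitude, nor the collisions $\mathcal C_{22}$ among excitations, which are customarily neglected at low temperature.
\end{remark}

In physical terms, the thermal cloud acts as Landau's normal fluid: by \eqref{main2}, its number, momentum and energy densities are those of the two-fluid model up to $O(\ep)$. The factor $\ep/(\ep+|p|)$ reflects the fact that phonons with $|p|\lesssim\ep$ have no time to thermalize.

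\bigskip

For the classical Boltzmann equation, the compressible Euler limit is due to Nishida \cite{Ni} and Caflisch \cite{Ca}; see \cite{GJ} for a self-consistent Poisson field. Two obstacles keep those arguments from applying here.

First, the equilibrium is singular at $p=0$, and the collision frequency vanishes there like $|p|$. There is no spectral gap, and each term of the Hilbert expansion is more singular than the previous one. We use only one corrector. We differentiate only along dilations and rotations in $p$, which are compatible with the energy surfaces even as these degenerate.

Second, the force in \eqref{K} contains $\nabla n$ and $\nabla v$, and the equations for $n,v$ contain gradients of moments of $f$. Energy estimates therefore lose a derivative, and systems of this kind can be ill-posed \cite{BDFG}. We show that \eqref{stable} implies a Penrose condition. From it we deduce that both $U$ and the moments of $f$ gain half a derivative, at the cost of a factor $\ep^{-1/4}$. The terms that lose a derivative are small enough to pay this cost.

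The use of a Penrose condition against such a loss is due to Han-Kwan and Rousset \cite{HKR}, and was extended to a fluid--kinetic system in \cite{EHK}. Our Lemma \ref{avg} is a version of their averaging estimate, and of that of \cite{GLPS}, for curved characteristics and a degenerate group velocity. The uniform Sobolev estimates follow the scheme of Yong \cite{Yong} for relaxation systems, with derivatives modified as in Kato's adiabatic theorem \cite{Kato}.

\bigskip

The paper is organized in four further sections.
\begin{itemize}
\item Section \ref{sec-cons} uses the conservation laws to put \eqref{K} in a symmetric perturbative form.
\item Section \ref{sec-surf} studies the energy surfaces and estimates the collision operator.
\item Section \ref{sec-mom} proves the gain of regularity for moments and the basic linear estimate.
\item Section \ref{sec-unif} derives bounds that are uniform in $\ep$ and proves Theorem \ref{main}.
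\end{itemize}

\section{Conservation laws and the perturbation system}\label{sec-cons}

The two-fluid solution is fixed from now on. We write $\bar U=(\bar n,\bar v)$ and $D_t=\partial_t+u\cdot\nabla_x$. The parameter $\ep$ is small, and the constants in $\lesssim$ and $\approx$ do not depend on it.

~\\
{\bf Scaled momentum.} We replace $p$ by $\xi=p/\sqrt n$, and set
\[
k=|\xi|,\qquad\sigma=\xi/k,\qquad\br k=\sqrt{1+k^2},\qquad E=\cE(k)=k\br k .
\]
Then $\omega=nE$ and $\mathcal C_{12}=\gamma(n)Q$, where $\gamma=n^2\kappa_0$ and $Q$ is the operator \eqref{C12} with $n=\kappa_0=1$. Thus the energy surfaces no longer depend on the solution. The transport operator in \eqref{K} becomes the derivative $\cT_U$ along the characteristics
\begin{equation}\label{char}
\dot x=v+\sqrt n\,\cE'(k)\sigma,\qquad
\dot\xi=-\frac{k\,\nabla n}{2\sqrt n\br k}-(\nabla v)\xi-\frac{\partial_tn+\dot x\cdot\nabla n}{2n}\,\xi ,
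\end{equation}
where $(\nabla v)\xi=\sum_i\xi_i\nabla v_i$. The flow preserves $n^{3/2}dx\,d\xi$. Since $|\dot p|\lesssim|p|$, the length $k$ changes by at most a bounded factor along a characteristic.

~\\
{\bf Norms.} Let $Z_0=E\partial_E$ and $(Z_1,Z_2,Z_3)=\xi\times\nabla_\xi$. The letter $Y$ denotes any of the seven fields $\partial_{x_i},Z_m$, and $Y^\alpha$ is a word of length $|\alpha|$ in them. We write $\beta\prec\alpha$ if $|\beta|\le|\alpha|$ and $\beta$ is strictly shorter than $\alpha$ when each $Z_0$ is counted twice. We set
\[
\br{g,h}=\int gh\,d\xi,\qquad\|g\|_{\mathsf w}^2=\iint\mathsf w|g|^2dx\,d\xi,\qquad\|g\|_{H^s_{\mathsf w}}=\sum_{|\alpha|\le s}\|Y^\alpha g\|_{\mathsf w},
\]
and omit the weight $\mathsf w=1$. For functions of $x$ alone, $\|\cdot\|$ and $H^s$ have their usual meaning. Sobolev's inequality on dyadic shells gives
\begin{equation}\label{sob}
|g|\lesssim k^{-3/2}\|g\|_{H^4}.
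\end{equation}
Let $\cS$ be the class of functions $a(t,x,\xi)$ for which every $\br k^m\partial_t^lY^\alpha a$ is bounded.

~\\
{\bf Linearization.} For $U$ near $\bar U$, let $\phi_U$ and $M_U$ be given by \eqref{BE} with the fixed fields $\Theta,u$, and viewed as functions of $\xi$. Thus
\[
\phi_U=\big(nE-\sqrt n\,(u-v)\cdot\xi\big)/\Theta\approx E,\qquad\phi_U\ge\tfrac34\phi_{\bar U},\qquad Q[M_U]=0 .
\]
We put $\bar M=M_{\bar U}$, $\mu=\sqrt{\bar M(1+\bar M)}$ and $\vartheta=(\Theta\bar n^{3/2})^{-1/2}$. Define the linear operator $L$ and the quadratic operator $\Gamma$ by
\[
\mu^{-1}Q[\bar M+\mu g]=-\gamma(\bar n)^{-1}Lg+\Gamma(g,g).
\]
Let $P$ be the orthogonal projection of $L^2(d\xi)$ onto the span of $\mu E,\mu\xi_1,\mu\xi_2,\mu\xi_3\in\cS$, and let $P^\perp=1-P$. Conservation of energy and momentum gives $PLg=P\Gamma(g,g)=0$.

We shall look for a solution of the form
\begin{equation}\label{ansatz}
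U=\bar U+\ep V,\quad V=(V_0,\vec V),\qquad f=M_U+\ep\vartheta\mu g .
\end{equation}
The conjugated transport operator is
\begin{equation}\label{tau}
\sT_Ug:=(\vartheta\mu)^{-1}\cT_U(\vartheta\mu g)=\cT_Ug+\tau_0g=\partial_tg+\sum_Y\tau_YYg+\tau_0g .
\end{equation}
By \eqref{char}, each coefficient has the form $\tau=\tau^0+\tau^1\cdot\nabla_{t,x}U$, where $\tau^0,\tau^1$ are functions of $(t,x,\xi,U)$ that are $O(\br k^3)$ together with all their derivatives in $Y$ and $U$. Finally, set
\[
\cA=\partial_U^2\mathcal F(\bar U)>0,\qquad b=\frac{\mu}{\Theta\vartheta}\Big(\frac k{2\br k},\sqrt{\bar n}\,\xi\Big)\in\cS^4,\qquad\cJ V=(\dv\vec V,\nabla V_0).
\]
The operator $\cJ$ is skew-adjoint.

\begin{lemma}\label{pert}
Let $\curl\vec V=0$. Under \eqref{ansatz}, the system \eqref{K} is equivalent to
\begin{equation}\label{P}
\begin{aligned}
&\sT_Ug+\ep^{-1}Lg=\ep^{-1}S^0+b\cdot D_tV+b'\cdot V+\cN,\\
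&D_tV+\mathcal BV+\cJ\big(\cA V+\br{b,g}+\ep\cN'\big)=0 .
\end{aligned}
\end{equation}
Here $S^0\in\cS$ and $b'\in\cS^4$ are fixed, $PS^0=0$, and $\mathcal BV=(V_0\dv u,(\nabla u)\vec V)$. The term $\cN'$ is a smooth function of $(t,x,\ep V,V,\br{b,g})$, and
\begin{equation}\label{N}
\begin{aligned}
\cN&=\ep a_1[V,D_tV]+\ep a_2[V,V]+\cN_c,\qquad q=a_0\cdot V,\\
\cN_c&=\frac{\gamma(\bar n)-\gamma(n)}{\ep\gamma(\bar n)}Lg+\vartheta\gamma(n)\big(\Gamma(q+g,q+g)-\Gamma(q,q)\big).
\end{aligned}
\end{equation}
The coefficients of the vector $a_0$ and of the bilinear forms $a_1,a_2$ belong to $\cS$ and depend smoothly on the additional argument $\ep V$. Moreover $P\cN_c=0$.
\end{lemma}

\begin{proof}
In this proof, derivatives of $H$ are taken at fixed $p$. From $\cT_UH=\partial_tH$ and $\cT_Up=-\nabla_xH$ we get
\[
\cT_U\phi_U=\Theta^{-1}\big(\partial_UH\cdot D_tU-\phi_U\,\cT_U\Theta-p\cdot\cT_Uu\big),\qquad\partial_UH=\Big(\frac k{2\br k},\sqrt n\,\xi\Big).
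\]
Only the first term contains derivatives of $U$. Therefore
\[
-(\vartheta\mu)^{-1}\cT_UM_U=\frac{M_U(1+M_U)}{\vartheta\mu}\,\cT_U\phi_U=b_U\cdot D_tU+a_U,
\]
where $b_U,a_U$ are smooth in $U$ with values in $\cS$, and $b_{\bar U}=b$. Call $S^0$ the value of this expression for $U=\bar U$, and write $M_U=\bar M+\ep\vartheta\mu q$. Taylor's formula and $Q[f]=Q[f]-Q[M_U]$ give the first equation in \eqref{P}.

The last two equations in \eqref{K} read
\[
\partial_tU+\cJ\Big(\partial_U\mathcal F(U)+\big(u\cdot v-\tfrac12|u|^2,\,nu\big)+\ep\int\partial_UH\,\vartheta\mu g\,dp\Big)=0,
\]
and $\bar U$ solves this with $g=0$. Since $\vartheta\bar n^{3/2}=(\Theta\vartheta)^{-1}$, the components of the integral are those of $\br{b,g}$, multiplied by $(n/\bar n)^{3/2}$ or $(n/\bar n)^2$. Also $\cJ(u\cdot\vec V,V_0u)=u\cdot\nabla V+\mathcal BV$. Subtracting the two equations gives the second equation in \eqref{P}.

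It remains to check $PS^0=0$, that is, $\int\phi\,\cT M\,dp=0$ and $\int p\,\cT M\,dp=0$ for the two-fluid solution (we drop the bars). We have $\nabla_pH=u+\Theta\nabla_p\phi$. Moreover $\phi\,\cT M=\cT(\phi M-\log(1-e^{-\phi}))$, and the function in parentheses has integral $\mathsf s$. Integration by parts gives
\begin{align*}
\int\phi\,\cT M\,dp&=\partial_t\mathsf s+\dv(\mathsf su),\\
\int p\,\cT M\,dp&=\partial_t(\rho_nw)+\sum_i\partial_i(u_i\rho_nw)-\nabla\Psi+\partial_n\Psi\,\nabla n+\rho_n(w\cdot\nabla)v .
\end{align*}
The first line vanishes. The equations for $n$ and $v$ in \eqref{TF} imply
\[
\partial_t(nv)+\dv(nv\otimes v)+v\dv(\rho_nw)+n\nabla\mu_c=0 .
\]
Adding this to the second line produces the left side of the equation for $\mathbf j$, which also vanishes.
\end{proof}

\begin{remark}\label{sym}
The system \eqref{TF} can be symmetrized by Godunov's method. Put $\lambda=(\lambda_0,\vec\lambda)=\partial_U(\mathcal F-\frac12n|u|^2)$, and view $\mathcal L=\lambda\cdot U-\mathcal F+\frac12n|u|^2$ as a function of $(\lambda,\Theta,u)$. Its gradient is $\mathcal L'=(n,v,\mathsf s,\mathbf j)$. Its Hessian is positive, by \eqref{stable} and the strict concavity of $\Psi$ in $(\Theta,w)$. For $\curl v=0$, the system \eqref{TF} is
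\[
\partial_t\mathcal L'+\sum_i\partial_i(u_i\mathcal L)'+\big(\dv\vec\lambda,\ \nabla\lambda_0+(\nabla u)v-v\dv u,\ 0,\ v\dv\vec\lambda-(\nabla\vec\lambda)v\big)=0 .
\]
This system is symmetric hyperbolic and preserves $\curl v=0$.
\end{remark}

\section{Energy surfaces}\label{sec-surf}

Given $\xi$, there are two energy surfaces:
\begin{align*}
&i=0:\quad\xi_2=\xi-\xi_1,\quad E_2=E-E_1,\quad0<E_1<E;\\
&i=1:\quad\xi_2=\xi+\xi_1,\quad E_2=E+E_1,\quad0<E_1<\infty .
\end{align*}
As in \cite[Section 3]{NT}, we parametrize them by the size of $\xi_1$ and the azimuth $\varphi$ around $\xi$. In bipolar coordinates $d\xi_1=k^{-1}k_1k_2\,dk_1dk_2d\varphi$. Put $j=k^2/\cE'(k)\approx k^2/\br k$, so that $d\xi=j\,dE\,d\sigma$, and define
\[
B_i(F,G)(\xi)=\int\!\!\int_0^{2\pi}j_1j_2\,F(\xi_1)G(\xi_2)\,d\varphi\,dE_1,\qquad i=0,1 .
\]
Then
\begin{equation}\label{Q}
\begin{aligned}
Q[f]&=B_0(f,f)+2B_1(1+f,f)-\big(B_0(1,1)+\Lambda[f]\big)f,\\
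\Lambda[F]&=2B_0(F,1)+2B_1(F,1)-2B_1(1,F).
\end{aligned}
\end{equation}
We write $B_i^a$ when a bounded factor $a$ is inserted in the integrand. Let $|h|_\infty$ and $|h|_1$ be the norms of $k\mapsto\|h\|_{L^2(dx\,d\sigma)}$ in $L^\infty$ and in $L^1(k^2dk)$. Averaging over circles is a contraction of $L^2(\mathbb S^2)$, so
\begin{equation}\label{basic}
|B^a_i(F,h)|_\infty+|B^a_i(h,F)|_\infty\lesssim\sup|jF|\;|h|_1 .
\end{equation}

\begin{lemma}\label{leib}
The difference $Y^\alpha B_i(F,G)-B_i(F,Y^\alpha G)$ is a finite sum of terms $B_i^a(Y^\beta F,Y^{\beta'}G)$ with $|\beta|+|\beta'|\le|\alpha|$ and $\beta'\prec\alpha$. The same holds with the roles of $F$ and $G$ exchanged.
\end{lemma}

\begin{proof}
A resonant triangle is determined by $E$, the ratio $E_1/E$, and the frame formed by $\sigma$ and the unit normal $N$ of the triangle. We lift $Z_1,Z_2,Z_3$ to rigid rotations of the triangle, and $Z_0$ to $E\partial_E$ with the ratio and the frame fixed. Using the ratio as the variable of integration, we can differentiate under the integral sign along the lifted fields. We have $Z_m[F(\xi_l)]=(Z_mF)(\xi_l)$ for $m\ge1$, and
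\begin{equation}\label{lift}
Z_0[F(\xi_l)]=(Z_0F)(\xi_l)+(Z_0\theta_l)\sum_{m=1}^3N_m(Z_mF)(\xi_l),
\end{equation}
where $\theta_l$ is the oriented angle from $\xi$ to $\xi_l$.

Call a positive function $h$ of the energies {\em tame} if $|Z_0^mh|\le C_mh$ for all $m$. Sums, products, real powers and averages of uniformly tame functions are tame. Let $\kappa=\cE^{-1}$. Since
\[
E\partial_E=\frac{1+k^2}{1+2k^2}\,k\partial_k,\qquad\cE'=\frac{1+2k^2}{\br k},\qquad\cE''=\frac{k(3+2k^2)}{\br k^3},
\]
the functions $\kappa$, $\kappa'$, $-\kappa''=\cE''/\cE'^3$ and $j$ are tame. The triangle has sides $\kappa(r),\kappa(r'),\kappa(r+r')$ for some $r,r'>0$, and
\begin{align*}
\kappa(r)+\kappa(r')-\kappa(r+r')&=rr'\int_0^1\!\!\int_0^1(-\kappa'')(sr+s'r')\,ds\,ds',\\
\kappa(r+r')-\kappa(r)&=r'\int_0^1\kappa'(r+sr')\,ds .
\end{align*}
So the triangle is nondegenerate for all $r,r'$, and the sum of any two sides minus the third is tame. By the half-angle formula, each of its angles is $2\arctan h$ with $h$ tame. Hence $Z_0^m\theta_l$ is bounded for every $m$. The lemma follows by induction on $|\alpha|$, because the last term of \eqref{lift} replaces $Z_0$ by a rotation.
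\end{proof}

The next lemma records the cancellation between absorption and stimulated emission of long phonons.

\begin{lemma}\label{cancel}
If $|Y^\beta F|\le k^{-5/2}e^{-k}$ for $|\beta|\le|\alpha|+1$, then $|Y^\alpha\Lambda[F]|\lesssim k$.
\end{lemma}

\begin{proof}
For $k\ge1$, use Lemma \ref{leib} in each term of $\Lambda$. If $k'$ is the length of the argument of $F$, the factor $j$ of the other argument is $O(\br k\br{k'})$, and the bound follows.

For $k\le1$, the first term is $O(k^{5/2})$. In the difference of the other two, write
\[
F(\xi_1+\xi)-F(\xi_1)=\int_0^1\xi\cdot\nabla_\xi F(\xi_1+s\xi)\,ds .
\]
The function $k^2=(\sqrt{1+4E^2}-1)/2$ is convex in $E$, so $k_2^2\ge k^2+k_1^2$, that is, $\xi\cdot\xi_1\ge0$. Hence $k_1\le|\xi_1+s\xi|\approx k_1+sk$. By \eqref{lift}, the derivatives of $\xi$ and $\xi_1$ along the lifted fields are $O(k)$ and $O(k_1)$. The derivatives of order at most $|\alpha|$ of the displayed difference are therefore bounded by a constant times
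\[
ke^{-k_1}\int_0^1(k_1+sk)^{-7/2}ds\le k\,e^{-k_1}k_1^{-5/2}(k_1+k)^{-1}.
\]
We conclude by integrating against $j_1j_2\,dE_1\le k_1^2(k_1+k)^2dk_1$.
\end{proof}

On a triangle $\xi=\xi_1+\xi_2$, the formula $\mu=1/(2\sinh(\phi_{\bar U}/2))$ gives $1+\bar M_1+\bar M_2=\mu_1\mu_2/\mu$ and $\bar M_1-\bar M=\mu_1\mu/\mu_2$. It follows that $L=\nu-K$, where
\begin{equation}\label{L}
\begin{aligned}
\nu&=\gamma(\bar n)\big(B_0(1,1)+\Lambda[\bar M]\big)=\gamma(\bar n)\mu^{-1}\big(B_0(\mu,\mu)+2B_1(\mu,\mu)\big),\\
Kg&=2\gamma(\bar n)\big(B_0(\mu,g)+B_1(\mu,g)-B_1(g,\mu)\big).
\end{aligned}
\end{equation}
The operator $L$ is symmetric, and integration over these triangles gives
\begin{equation}\label{form}
\br{Lg,g}=\gamma(\bar n)\iiint j_1j_2\,\mu\mu_1\mu_2\Big(\frac g\mu-\frac{g_1}{\mu_1}-\frac{g_2}{\mu_2}\Big)^2d\varphi\,dE_1\,d\xi .
\end{equation}

\begin{lemma}\label{lin}
The following statements hold, also when $\partial_t$ is allowed among the fields $Y$.
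\begin{itemize}
\item[(a)] $\nu\approx k+k^4$ and $|Y^\alpha\nu|\lesssim\nu$.
\item[(b)] $\|Lg\|_{1/\nu}\lesssim\|g\|_\nu$ and $\|[Y^\alpha,L]g\|_{1/\nu}\lesssim\sum_{\beta\prec\alpha}\|Y^\beta g\|_\nu$.
\item[(c)] If $m\ge-1$ and $|Y^\beta g|\le k^{-2}\br k^{-m}$ for $|\beta|\le|\alpha|$, then $|Y^\alpha Kg|\lesssim\br k^{-m-1}$.
\item[(d)] $\br{(L+P)g,g}\gtrsim\br{\nu g,g}$. In particular, $\br{Lg,g}\gtrsim\br{\nu P^\perp g,P^\perp g}$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $B_0(1,1)\approx k^5/\br k$. The first formula for $\nu$ and Lemmas \ref{leib} and \ref{cancel} give the upper bounds in (a), and the lower bound for large $k$. For bounded $k$, the second formula gives $\nu\gtrsim\mu^{-1}\gtrsim k$.

Since $\int\nu^{-1}d\xi<\infty$, we have $\|h\|_{1/\nu}\lesssim|h|_\infty$ and $|h|_1\lesssim\|h\|_\nu$. Also $j|Y^\beta\mu|\lesssim e^{-c_0E}$. So (b) follows from Lemma \ref{leib} and \eqref{basic}. For (c), use in addition $j|Y^\beta g|\lesssim\br k^{-m-1}$ and $\br k\lesssim\br{k_1}\br{k_2}$.

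For (d), note that $L+P:L^2(\nu\,d\xi)\to L^2(\nu^{-1}d\xi)$ is nonnegative and, by the same bounds, norm continuous in $(t,x)$. It is thus enough to prove, for fixed $(t,x)$, that $K$ is compact and that $\ker L$ is the range of $P$.

{\em Compactness.} Let $\xi'$ be the argument of $g$ in one of the terms of $K$. The part of that term where $(k,k')$ lies in a given set has norm at most a constant times $(\iint(\nu\nu')^{-1}d\xi\,d\xi')^{1/2}$, the integral being taken over that set. So we may restrict the three energies to a compact subset of $(0,\infty)$. There the factor $\mu$ is a continuous function of $(\xi,\xi')$, hence a uniform limit of finite sums of products $a(\xi)a'(\xi')$. This reduces the question to a rotation invariant operator. On spherical harmonics of degree $l$, it acts by a fixed bounded kernel in $(E,E')$ times the Legendre polynomial of degree $l$ at $\cos\theta$, where $\theta=\theta(E,E')\in(0,\pi)$. Its Hilbert--Schmidt norm in $(E,E')$ tends to zero as $l\to\infty$, which proves compactness.

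{\em Kernel.} By \eqref{form}, $Lg=0$ if and only if $g/\mu$ is additive on almost every resonant triangle. This property passes to each spherical harmonic component of $g/\mu$. Write the component of degree $l$ as $(h(E),\mathcal Z_\sigma)_{L^2(\mathbb S^2)}$, where $h(E)$ is a harmonic of degree $l$ and $\mathcal Z_\sigma$ is the zonal harmonic with pole $\sigma$. By irreducibility, additivity on all rotated copies of a triangle means
\[
h(E_1+E_2)\otimes\mathcal Z_\sigma=h(E_1)\otimes\mathcal Z_{\sigma_1}+h(E_2)\otimes\mathcal Z_{\sigma_2}.
\]
The three directions lie on a great circle, and no two are parallel. For $l\ge2$, the restrictions of the harmonics to this circle include $e^{il\theta},e^{i(l-2)\theta},e^{i(l-4)\theta}$. A Vandermonde determinant then shows that the three zonal harmonics are independent, so $h=0$. For $l=1$, their only linear relation is $k\sigma=k_1\sigma_1+k_2\sigma_2$, so $h/k$ is constant. For $l=0$, we have Cauchy's equation almost everywhere, so $h/E$ is constant.
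\end{proof}

To estimate $\Gamma$, put $\hat\mu=1+\bar M=e^{\phi_{\bar U}/2}\mu$. Then $|Y^\alpha\hat\mu|\lesssim\hat\mu\approx\br k/k$. By \eqref{Q} and the additivity of $\phi_{\bar U}$, we may take
\begin{equation}\label{Gamma}
\Gamma(g,h)=\hat\mu^{-1}\big(B_0(\hat\mu g,\hat\mu h)+2B_1(\bar Mg,\hat\mu h)\big)-g\,\Lambda[\mu h].
\end{equation}
We introduce
\[
\nu_\ep=1+\frac\nu\ep,\qquad\varpi=\frac{\br k^{-8}}{\ep+k},\qquad\tri g=\|g\|_{H^{10}}+\max_{|\alpha|\le5}\sup_{x,\xi}\frac{|Y^\alpha g|}{\varpi}.
\]

\begin{lemma}\label{nonlin}
For $|\alpha|\le5$,
\begin{equation}\label{nl1}
|Y^\alpha Lg|\lesssim\br k^{-5}\tri g,\qquad|Y^\alpha\Gamma(g,h)|\lesssim\br k^{-5}\tri g\,\tri h .
\end{equation}
Moreover,
\begin{gather}
\|\Gamma(g,h)\|_{1/\nu_\ep}+\|\Gamma(h,g)\|_{1/\nu_\ep}\lesssim\ep^{1/3}\tri g\,\|h\|_{1+\nu},\label{nl2}\\
\|\Gamma(g,h)\|_{H^{10}_{1/\nu_\ep}}\lesssim\ep^{1/3}\big(\tri g\,\|h\|_{H^{10}_{1+\nu}}+\tri h\,\|g\|_{H^{10}_{1+\nu}}\big).\label{nl3}
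\end{gather}
\end{lemma}

\begin{proof}
Let $|\beta|\le5$. The definition of $\varpi$, together with \eqref{sob} and Lemma \ref{cancel}, gives
\begin{equation}\label{low}
j|Y^\beta(\hat\mu g)|+j|Y^\beta(\bar Mg)|\lesssim\br k^{-8}\tri g,\qquad|Y^\beta\Lambda[\mu g]|\lesssim k\,\tri g .
\end{equation}
Since $\max(k_1,k_2)\ge k/2$, these bounds and Lemmas \ref{leib} and \ref{lin} prove \eqref{nl1}.

For \eqref{nl2}, let $\tri g=1$. By \eqref{basic} and \eqref{low}, the terms containing $B_0,B_1$ have $|\cdot|_\infty$ norm at most $C|\hat\mu h|_1\lesssim\|h\|_{1+\nu}$, and $\|\cdot\|_{1/\nu_\ep}\lesssim\ep^{1/2}|\cdot|_\infty$. For $h\Lambda[\mu g]$, use \eqref{low} and $k^2/\nu_\ep\lesssim\ep$. For $g\Lambda[\mu h]$, note that $\|\Lambda[\mu h]\|_{L^2(dx\,d\sigma)}\lesssim\br k\,|\br k\mu h|_1\lesssim\br k\|h\|$, and that
\[
\int\varpi^2\br k^2\nu_\ep^{-1}d\xi\lesssim\ep\log(1/\ep).
\]
Finally, after applying $Y^\alpha$ with $|\alpha|\le10$ to \eqref{Gamma}, one of the two arguments carries at most five derivatives in each term. The same three bounds then give \eqref{nl3}.
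\end{proof}

\section{Moment estimates}\label{sec-mom}

In this section $U$ is a given function on $[0,T']$, $T'\le T$, such that
\begin{equation}\label{H}
\|U-\bar U\|_{H^{10}}+\|\partial_t(U-\bar U)\|_{H^9}\le\ep^{1/2}.
\end{equation}
Constants do not depend on $U$ or $T'$. We write $\|\cdot\|_\pm$ for the norm of $L^2(0,T';H^{\pm1/2}(\TT^3))$. All solutions considered are {\em regular}: every $\br k^mY^\alpha g$, $Y^\alpha V$ and $Y^\alpha\partial_tV$ is bounded and continuous, with bounds that may depend on $\ep$.

\begin{lemma}\label{schur}
Let $I$ be an interval, $|I|\le1$, and let $0<\theta\le1$. Let $\cM_{t,t'}$ be operators on $L^2(\TT^3)$ with
\[
\|\cM_{t,t'}\|\le A_0,\qquad\|\cM_{t,t'}\Delta\|+\|\cM_{t,t'}^*\Delta\|\le A_0(\theta|t-t'|)^{-2}.
\]
Then $h\mapsto\int_I\cM_{t,t'}h(t')\,dt'$ maps $L^2(I;H^{-1/2})$ to $L^2(I;H^{1/2})$ with norm $O(A_0/\theta)$. The same holds for the integral over $t'<t$.
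\end{lemma}

\begin{proof}
The block of $\cM_{t,t'}$ between dyadic frequencies $N,N'\ge1$ has norm at most $CA_0\br{\theta\max(N,N')|t-t'|}^{-2}$. Its integral in $t$ or in $t'$ is at most $CA_0/(\theta\max(N,N'))$. The matrix $\sqrt{NN'}/\max(N,N')$ is bounded on $\ell^2$, and the lemma follows from Schur's test.
\end{proof}

Let $\chi_\delta(k)$, $\delta\in2^{\mathbb Z}$, be a smooth dyadic partition of unity. By ``$k\approx\delta$'' we mean a shell $\delta/C\le k\le C\delta$ containing every characteristic that meets the support of $\chi_\delta$.

We use the group velocity $z=\cE'(k)\sigma$ as a coordinate. The derivative of $\cE'$ with respect to $k^2$ is positive on $[0,\infty)$, so $(k^2,\sigma)\mapsto z$ is a diffeomorphism onto $\{|z|\ge1\}$. By \eqref{char}, $\dot\xi/k$ is a smooth function of $(k^2,\sigma)$. Hence the characteristic field is $C^3$ in $(x,z)$ up to $|z|=1$. On $k\approx\delta$ it is bounded in $C^3$ uniformly in $\delta$, once $z$ is divided and $t$ is multiplied by $\br\delta$.

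Let $\Phi_{t',t}$ be the flow from time $t$ to time $t'$, and suppose $\br\delta|t-t'|\le c_1$, with $c_1$ small. In the rescaled variables, $\Phi_{t',t}$ is within $O(\br\delta|t-t'|)$ of the identity in $C^3$. Its $x$-component is therefore
\begin{equation}\label{flow}
x-(t-t')y,\qquad\text{with}\quad\partial_zy=\sqrt{n(t,x)}\,\mathrm{Id}+O(\br\delta|t-t'|)\ \text{ in }C^2_z .
\end{equation}
Here $y$ is the mean of $\dot x$ along the characteristic. Set
\[
[\psi]_\delta=\delta^{1/2}\br\delta\max_{|\alpha|\le2}\ \sup_{t,\,x,\,k\approx\delta}|Y^\alpha\psi|,\qquad d_\delta=1+\frac{\delta+\delta^4}\ep .
\]

\begin{lemma}\label{avg}
If $\cT_UG=S+\sum_i\psi_i(t,x,\xi)\zeta_i(t,x)$, then
\[
\|\br{\chi_\delta\psi,G}\|_+\lesssim[\psi]_\delta\Big\{d_\delta^{1/4}\Big(\sup_t\|G\|+\big\|\|S\|_{1/\nu_\ep}\big\|_{L^2_t}\Big)+\sum_i[\psi_i]_\delta\|\zeta_i\|_-\Big\}.
\]
\end{lemma}

\begin{proof}
Let $I=[t_0,t_1]$ with $\br\delta|I|\le c_1$. For $t,t'\in I$ and $h=h(x)$, consider
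\[
\cM_{t,t'}h(x)=\int\chi_\delta\,\psi(t,x,\xi)\,(\psi'h)\big(t',\Phi_{t',t}(x,\xi)\big)\,d\xi .
\]
Put $\theta=\delta^2/\br\delta^2$. The Cauchy--Schwarz inequality and the invariance of $n^{3/2}dx\,d\xi$ give $\|\cM_{t,t'}\|\lesssim\theta[\psi]_\delta[\psi']_\delta$. By \eqref{flow}, each derivative of $h$ can be written as $(t-t')^{-1}$ times a vector field in $z$, bounded in $C^2$, applied to $h(x-(t-t')y)$. In $\cM_{t,t'}\Delta h$ we do this twice and integrate by parts. Since $|z|-1\approx k^2$ for $k\le1$, each $z$-derivative of the amplitudes or of the Jacobian $d\xi/dz$ costs at most $C/\theta$. The adjoint has the same form, with $t,t'$ exchanged and with factors $n^{\pm3/2}$. By Lemma \ref{schur},
\begin{equation}\label{MM}
\Big\|\int\cM_{t,t'}h(t')\,dt'\Big\|_{L^2(I;H^{1/2})}\lesssim[\psi]_\delta[\psi']_\delta\|h\|_{L^2(I;H^{-1/2})},
\end{equation}
where the integral is over $I$ or over $[t_0,t]$.

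Let $\mathcal UG_0=\br{\chi_\delta\psi,G_0\circ\Phi_{t_0,t}}$ for $G_0\in L^2(n(t_0)^{3/2}dx\,d\xi)$. Then $\mathcal U\mathcal U^*$ is the operator in \eqref{MM} with $\psi'=n^{-3/2}\chi_\delta\psi$. So $\mathcal U$ has norm $O([\psi]_\delta)$ into $L^2(I;H^{1/2})$. In Duhamel's formula on $I$, the terms coming from $G(t_0)$ and $S$ therefore contribute at most
\begin{equation}\label{free}
C[\psi]_\delta\Big(\|G(t_0)\|+|I|^{1/2}d_\delta^{1/2}\big\|\|S\|_{1/\nu_\ep}\big\|_{L^2(I)}\Big).
\end{equation}
The terms $\psi_i\zeta_i$ are bounded by \eqref{MM}. Now cut $[0,T']$ into $O(d_\delta^{1/2})$ such intervals, of length at most $d_\delta^{-1/2}$, and sum the squares.
\end{proof}

We come to the Penrose condition. Let
\[
\bc=v+\sqrt n\,z-u,\qquad\cA'=\cA+\int b\otimes b\,d\xi,\qquad\chi^R=\sum_{1/R\le\delta\le R}\chi_\delta .
\]
For $\eta\in\mathbb S^2$, let $\Pi_\eta$ be the orthogonal projection of $\mathbb C^4$ onto the span of $(1,0)$ and $(0,\eta)$. Let $\Pi$ be the Fourier multiplier equal to $\Pi_{l/|l|}$ at frequencies $l\ne0$ and to zero at $l=0$. Then $\Pi\cJ=\cJ$.

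\begin{lemma}\label{penrose}
Freeze the coefficients $u,\cA',b,\bc$ at a point $(t_0,x_0)$, with $U=\bar U$, and let
\[
\cG_0W(t,x)=-\int_{t_0}^t\!\int\chi^R\,(b\otimes b)\,(\bc\cdot\nabla)W\big(t',x-(t-t')(\bc+u)\big)\,d\xi\,dt' .
\]
There are $R_0,C_0$, independent of $(t_0,x_0)$, such that for $R\ge R_0$, $I=[t_0,t_1]$ and $W=\Pi W$,
\[
\|W\|_{L^2(I;H^{1/2})}\le C_0\big(\|W(t_0)\|+\|D_tW+\cJ(\cA'+\cG_0)W\|_{L^2(I;H^{-1/2})}\big).
\]
\end{lemma}

\begin{proof}
Let $J_\eta$ be the involution of the range of $\Pi_\eta$ that exchanges $(1,0)$ and $(0,\eta)$. On this range, and for $\operatorname{Im}\lambda>0$, define
\[
\mathcal D_R(\lambda)=-\lambda J_\eta+\Pi_\eta\Big(\cA'-\int\chi^R\,b\otimes b\,\frac{\bc\cdot\eta}{\bc\cdot\eta-\lambda}\,d\xi\Big)\Pi_\eta .
\]
We claim that
\begin{equation}\label{pen}
|\mathcal D_R(\lambda)^{-1}|\lesssim(1+|\lambda|)^{-1}\qquad\text{uniformly for }R\ge R_0 .
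\end{equation}
This implies the lemma. Indeed, extend $\Xi=D_tW+\cJ(\cA'+\cG_0)W$ by zero beyond $I$. Each Fourier mode $l=|l|\eta$ solves a Volterra equation. In the frame moving with $u$, its Laplace transform, taken with the kernel $e^{i|l|\lambda(t-t_0)}$, is
\[
i|l|\,J_\eta\mathcal D_R(\lambda)\,\widehat W_l=W_l(t_0)+\widehat\Xi_l .
\]
The estimate then follows from \eqref{pen} and the theorems of Paley--Wiener and Plancherel.

To prove \eqref{pen}, write $(\bc\cdot\eta-\lambda)^{-1}=i\int_0^\infty e^{is(\lambda-\bc\cdot\eta)}ds$. For $a\in\cS$, two integrations by parts in $z$ give
\[
\Big|\int\chi_\delta\,a\,e^{-is\bc\cdot\eta}d\xi\Big|\lesssim\delta^3\br\delta^{-6}\big(1+s\delta^2/\br\delta^2\big)^{-2}.
\]
The integral of this bound in $s$ is summable in $\delta$. Hence $\mathcal D_R+\lambda J_\eta$ is bounded, is continuous in $(\lambda,\eta,t_0,x_0)$ up to $\operatorname{Im}\lambda=0$, and converges uniformly as $R\to\infty$. By compactness, it suffices to prove that
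\[
\mathcal D_\infty(\lambda)=-\lambda J_\eta+\Pi_\eta\Big(\cA-\lambda\int\frac{b\otimes b}{\bc\cdot\eta-\lambda}\,d\xi\Big)\Pi_\eta
\]
is injective for $\operatorname{Im}\lambda\ge0$. For $\lambda=0$ this follows from $\cA>0$.

Suppose $\lambda\ne0$ and $\mathcal D_\infty(\lambda)W=0$, with $W=(W_0,W_1\eta)\ne0$. Then
\begin{equation}\label{disp}
-J_\eta W\cdot\overline W+\lambda^{-1}\cA W\cdot\overline W-\int\frac{|b\cdot W|^2}{\bc\cdot\eta-\lambda}\,d\xi=0 .
\end{equation}
If $\operatorname{Im}\lambda>0$, the left side has negative imaginary part. So $\lambda$ is real, and the integral is a boundary value. Its imaginary part vanishes, which forces $b\cdot W=0$ on the surface $z\cdot\eta=y_0$, where $y_0=(\lambda+w\cdot\eta)/\sqrt{\bar n}$. On this surface $\xi\cdot\eta=y_0k/\cE'$, so
\[
\frac{1+2k^2}{1+k^2}\,W_0+2\sqrt{\bar n}\,y_0W_1=0\qquad\text{for all large }k .
\]
Thus $W_0=0$ and $y_0=0$, that is, $\lambda=-w\cdot\eta$. Now $J_\eta W\cdot\overline W=0$, and \eqref{disp} multiplied by $\lambda$ reads
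\[
\cA W\cdot\overline W+C|W_1|^2\,(w\cdot\eta)\ \eta\cdot\!\int\mu^2\frac k{\cE'}\,\xi\,d\xi=0,\qquad C>0 .
\]
The function $\mu$ depends only on $k$ and $w\cdot\xi$, and increases with $w\cdot\xi$. The last integral is therefore a nonnegative multiple of $w$, and the left side is positive. This contradiction proves \eqref{pen}.
\end{proof}

We can now prove the basic linear estimate. Define
\begin{align*}
\|S\|_*&=\big\|\,\|PS\|+\|S\|_{1/\nu_\ep}\big\|_{L^2_t},\\
\mathsf E(g,V)&=\sup_t(\|g\|+\|V\|)+\ep^{-1/2}\big\|\|P^\perp g\|_\nu\big\|_{L^2_t},\\
\sN(g,V)&=\mathsf E(g,V)+\ep^{1/4}\big(\|V\|_++\|\br{b,g}\|_++\|\partial_tV\|_-\big).
\end{align*}
The growth of the coefficients in \eqref{tau} is controlled by the bound
\begin{equation}\label{growth}
\|\br k^3g\|_{1/(1+\nu)}\lesssim\|g\|_{1+\nu}\lesssim\|g\|+\|P^\perp g\|_\nu .
\end{equation}

\begin{proposition}\label{core}
Let $(g,V)$ be a regular solution, with $\curl\vec V=0$, of
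\begin{equation}\label{linsys}
\begin{aligned}
&\sT_Ug+\ep^{-1}Lg=b\cdot D_tV+S+\sum_i\psi_i\zeta_i,\\
&D_tV+\cJ(\cA V+\br{b,g})=S'+\zeta' .
\end{aligned}
\end{equation}
Assume that $\zeta_i=\zeta_i(t,x)$ and $|Y^\alpha\psi_i|\le\ep(\ep+k)^{-1}\br k^{-4}$ for $|\alpha|\le2$. Then, for small $\ep$, we have $\sN(g,V)\lesssim\mathsf R$, where
\[
\mathsf R=\|g(0)\|+\|V(0)\|+\|S\|_*+\|S'\|_{L^2_{t,x}}+\ep^{1/2}\sum_i\|\zeta_i\|_-+\ep^{-1/4}\|\zeta'\|_- .
\]
\end{proposition}

\begin{proof}
Let $X=\mathsf E(g,V)+\mathsf R$.

~\\
{\bf Averages.} For $\varrho\in C^\infty(\TT^3)$, put $W=\varrho V$ and $G=\varrho(g-b\cdot V)$. Then
\begin{equation}\label{loc}
\begin{aligned}
&\cT_UG=-b\cdot(\bc\cdot\nabla)W+\sum_i\psi_i\,\varrho\zeta_i+S_1,\\
&D_tW+\cJ(\cA'W+\br{b,G})=\varrho\zeta'+S_1' .
\end{aligned}
\end{equation}
The source $S_1$ includes the collision term, for which $\|\ep^{-1}Lg\|_{1/\nu_\ep}\lesssim\ep^{-1/2}\|P^\perp g\|_\nu$. Together with \eqref{growth}, this gives
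\[
\sup_t\|G\|+\big\|\|S_1\|_{1/\nu_\ep}\big\|_{L^2_t}+\|S_1'\|_{L^2_{t,x}}\le C_\varrho X .
\]
The components of $b$ and $b\otimes\bc$ satisfy $[\,\cdot\,]_\delta\lesssim m_\delta:=\delta^{1/2}\br\delta^{-3}$, and $[\psi_i]_\delta\lesssim m_\delta':=\ep m_\delta/(\ep+\delta)$. Summing geometric series, we find
\begin{gather*}
\sum m_\delta d_\delta^{1/4}\lesssim\ep^{-1/4},\qquad\sum m_\delta'd_\delta^{1/4}\lesssim\ep^{1/2},\qquad\sum m_\delta m_\delta'\lesssim\ep^{3/4},\\
\sum(m_\delta')^2\lesssim\ep,\qquad\sum_{\delta\notin[1/R,R]}m_\delta^2\lesssim R^{-1}.
\end{gather*}
Lemma \ref{avg} now gives, with $C$ independent of $\varrho$ and $R$,
\begin{align}
\|\br{b,G}\|_+&\le C\|W\|_++C_\varrho\ep^{-1/4}X,\label{av1}\\
\|\br{(1-\chi^R)b,G}\|_+&\le CR^{-1}\|W\|_++C_\varrho\ep^{-1/4}X,\label{av2}\\
\|\br{\psi_i,G}\|_+&\le C\ep^{3/4}\|W\|_++C_\varrho\ep^{1/2}X.\label{av3}
\end{align}

~\\
{\bf Freezing the coefficients.} Let $\varrho$ be a member of a finite partition of unity, supported in a ball $B(x_0,\ell)$. Cut $[0,T']$ into $O(\ep^{-1/2})$ intervals $I=[t_0,t_1]$ of length at most $\ep^{1/2}$. On each $I$, insert Duhamel's formula for $G$ in $\br{\chi^Rb,G}$. By \eqref{free} and \eqref{MM}, the terms coming from $G(t_0)$, $S_1$ and the $\zeta_i$ have total norm $\|\cdot\|_+$ at most $C_{R,\ell}\ep^{-1/4}X$.

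For the remaining term we use \eqref{flow}. When $\ep$ is small, $\xi\mapsto y$ is a diffeomorphism near the support of $\chi^R$. So this term is
\[
\cG W(t,x)=\int_{t_0}^t\!\int\mathsf k(t,t',x,y)\,\nabla W\big(t',x-(t-t')y\big)\,dy\,dt',
\]
with $\mathsf k$ supported in $|y|\le C_R$ and bounded by $C_R$ in $C^2_{x,y}$. The operator $\cG_0$ frozen at $(t_0,x_0)$ has the same form, with a smooth kernel $\mathsf k_0(y)$. The flow is within $C_R\ep^{1/2}$ of the identity in $C^3$, and \eqref{H} holds. Hence
\[
\|\mathsf k(t,t',x,\cdot)-\mathsf k_0\|_{C^2_y}\le C_R(|x-x_0|+\ep^{1/2}).
\]
Both $\cG W$ and $\cG_0W$ are supported in $B(x_0,2\ell)$ for small $\ep$. We may thus multiply $\mathsf k-\mathsf k_0$ by a cutoff supported in $B(x_0,3\ell)$. Call the product $\mathsf k'$, and let $s=t-t'$. The adjoint of $h\mapsto\int\mathsf k'(x,y)h(x-sy)\,dy$ is $h\mapsto\int\mathsf k'(x+sy,y)^{\top}h(x+sy)\,dy$. Two integrations by parts in $y$ show that Lemma \ref{schur} applies with $\theta=1$ and $A_0=C_R\ell+C_{R,\ell}\ep^{1/2}$. This bounds $\cG-\cG_0$ by $CA_0$ in $L^2(I;H^{1/2})$, on functions supported in $B(x_0,\ell)$.

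To freeze $\cA'$ and $u$ in \eqref{loc}, write the transport term in divergence form and use
\[
\|aW\|_{H^{1/2}}\lesssim\|a\|_{L^\infty}\|W\|_{H^{1/2}}+\|a\|_{C^1}\|W\| .
\]
Here $a$ is the variation of the coefficient, cut off to $B(x_0,2\ell)$, so that $\|a\|_{L^\infty}\lesssim\ell+\ep^{1/2}$. Finally, $\curl\vec V=0$ gives $\|(1-\Pi)W\|_{H^1}\le C_\ell\|V\|$, and $\cG_0$ is bounded on $L^2(I;H^{1/2})$ by Lemma \ref{schur}.

We apply Lemma \ref{penrose} to $\Pi W$ on each $I$ and sum the squares. With \eqref{av2}, we obtain
\[
\|W\|_+\le\big(CR^{-1}+C_R\ell+C_{R,\ell}\ep^{1/2}\big)\|W\|_++C_{R,\ell}\ep^{-1/4}X .
\]
Choose $R$, then $\ell$, then the upper bound on $\ep$, so that the bracket is at most $1/2$. Summing over the partition of unity gives $\|V\|_+\lesssim\ep^{-1/4}X$. Now \eqref{av1} and \eqref{av3} with $\varrho=1$, the bound $\|\br{\psi_i,b}\|_{C^1_x}\lesssim\ep$, and the equation for $V$ yield
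\begin{equation}\label{smooth}
\sN(g,V)\lesssim X,\qquad\|\br{\psi_i,g}\|_+\lesssim\ep^{1/2}X .
\end{equation}

~\\
{\bf Energy.} Multiply the first equation of \eqref{linsys} by $g$ and the second by $\cA V+\br{b,g}$, integrate, and add. The term containing $\cJ$ vanishes, and the two terms $\br{b,g}\cdot D_tV$ cancel. The coefficients of $\sT_U$ contribute $O(\|g\|^2_{1+\nu})$. By \eqref{growth} and Lemma \ref{lin}(d), for small $\ep$,
\begin{multline*}
\frac12\frac d{dt}\Big(\|g\|^2+\int\cA V\cdot V\,dx\Big)+\frac{c_0}\ep\|P^\perp g\|_\nu^2\le C(\|g\|^2+\|V\|^2)\\
+\int\Big(\br{PS,g}+\br{S,P^\perp g}+\sum_i\zeta_i\br{\psi_i,g}+(S'+\zeta')\cdot(\cA V+\br{b,g})\Big)dx .
\end{multline*}
By \eqref{smooth}, the last integral is $O(\mathsf RX)$ in $L^1_t$. Gronwall's lemma gives $\mathsf E^2\lesssim\mathsf R(\mathsf E+\mathsf R)$. Hence $X\lesssim\mathsf R$, and \eqref{smooth} completes the proof.
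\end{proof}

\section{Uniform bounds}\label{sec-unif}

We begin with the corrector, which removes the term $\ep^{-1}S^0$ from \eqref{P}.

\begin{lemma}\label{corr}
There is a function $g^0$ with $Lg^0=S^0$, $Pg^0=0$ and $kg^0\in\cS$.
\end{lemma}

\begin{proof}
In this proof, $\partial_t$ is one of the fields $Y$ and the norms include integration over $[0,T]$. Let $L_\theta=(1-\theta)\nu+\theta(L+P)$ for $0\le\theta\le1$. Lemma \ref{lin} gives
\[
\|Y^\alpha g\|_\nu\lesssim\|L_\theta Y^\alpha g\|_{1/\nu}\lesssim\|Y^\alpha L_\theta g\|_{1/\nu}+\sum_{\beta\prec\alpha}\|Y^\beta g\|_\nu .
\]
By induction, $\|g\|_{H^s_\nu}\approx\|L_\theta g\|_{H^s_{1/\nu}}$ uniformly in $\theta$. The method of continuity shows that $L+P:H^s_\nu\to H^s_{1/\nu}$ is invertible for every $s$.

Put $g^0=(L+P)^{-1}S^0$. Then $Pg^0=PS^0=0$, so $Lg^0=S^0$. Sobolev's inequality gives $|Y^\alpha g^0|\lesssim k^{-2}$. Repeated use of $g^0=\nu^{-1}(Kg^0+S^0)$ and Lemma \ref{lin}(c) improves this to $k^{-1}\br k^{-m}$ for every $m$.
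\end{proof}

The corrector has the singularity $1/k$. In the solution itself, transport cuts this singularity off at $k\approx\ep$.

\begin{lemma}\label{point}
Assume \eqref{H}. If $\sT_Ug+\ep^{-1}Lg=\ep^{-1}F$ and $g(0)=0$, then
\[
\sup_t\tri g\lesssim\sup_t\|g\|_{H^{10}}+\max_{|\alpha|\le5}\sup_{t,x,\xi}\br k^5|Y^\alpha F| .
\]
\end{lemma}

\begin{proof}
Normalize the right side to one. For $|\alpha|\le5$, the function $(\cT_U+\nu/\ep)Y^\alpha g$ differs from $\ep^{-1}Y^\alpha(Kg+F)$ by at most
\[
C\frac\nu\ep\sum_{|\beta|<|\alpha|}|Y^\beta g|+C\br k^3\sum_{|\beta|\le|\alpha|}|Y^\beta g| .
\]
Let $\mathbf g=\sum_{|\alpha|\le5}\theta^{|\alpha|}|Y^\alpha g|$, with $\theta$ a small constant. For small $\ep$ we get
\[
\cT_U\mathbf g+\Big(\frac\nu{2\ep}-C\Big)\mathbf g\le\frac1\ep\sum_{|\alpha|\le5}|Y^\alpha(Kg+F)| .
\]
Recall that $k$ changes by a bounded factor along characteristics, and that $\ep+\nu\approx(\ep+k)\br k^3$. So if the last sum is $O(\br k^{-m})$, then $\mathbf g\lesssim(\ep+k)^{-1}\br k^{-m-3}$. By Lemma \ref{lin}(c), the sum is then $O(\br k^{-\min(m+3,5)})$. By \eqref{sob} and Lemma \ref{lin}(c), we may start with $m=1/2$. After two steps $m=5$, and hence $\mathbf g\lesssim\varpi$.
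\end{proof}

We solve \eqref{P} by iteration. Given a regular pair $(\tilde g,\tilde V)$, let $(g,V)=\mathfrak F(\tilde g,\tilde V)$ be the solution of \eqref{P} with zero initial data, in which $U=\bar U+\ep\tilde V$ and $\cN,\cN'$ are evaluated at $(\tilde g,\tilde V)$.

For fixed $\ep$, this linear problem is solved by Friedrichs' method. Substitute $D_tV$ from the second equation into the first, and multiply the second by $\cA$. The first order coupling becomes the skew-adjoint operator $\mathcal C^*\cJ\mathcal C$, where $\mathcal C(g,V)=\cA V+\br{b,g}$. Multiplying $\sT_U-\partial_t+\ep^{-1}L$ by $(1+k/R)^{-4}$ gives a symmetric hyperbolic system with bounded coefficients. Its $H^s$ estimates are uniform in $R$, because $\nu$ absorbs all terms of size $\br k^3$. This includes $K$, which by Schur's test in the energy variables loses at most a factor $\br k$. Letting $R\to\infty$ gives a solution in every $H^s$. The proof of Lemma \ref{point}, with arbitrary orders and weights, shows that it is regular. Finally $\curl\vec V=0$, because $D_t\vec V+(\nabla u)\vec V$ is a gradient.

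The iterates are measured by
\begin{multline*}
\mathsf M(g,V)=\sup_t\big(\tri g+\|V\|_{H^{10}}+\|\partial_tV\|_{H^9}\big)+\big\|\|g\|_{H^{10}_{1+\nu}}\big\|_{L^2_t}\\
+\ep^{1/4}\sum_{|\alpha|\le10}\big(\|\partial_x^\alpha V\|_++\|\partial_x^\alpha\br{b,g}\|_++\|\partial_x^\alpha\partial_tV\|_-\big).
\end{multline*}

\begin{proposition}\label{iter}
There are $A,\ep_0>0$ such that, for $\ep\le\ep_0$, the map $\mathfrak F$ preserves the set of regular pairs with $\mathsf M\le A$ on $[0,T]$, and is a contraction on this set for the norm $\sN$.
\end{proposition}

\begin{proof}
Let $\mathsf M(\tilde g,\tilde V)\le A$. We write $C_A$ for constants that depend on $A$; all others are independent of it. We take $\ep$ small in terms of $A$, so that \eqref{H} holds.

~\\
{\bf Derivatives that commute with $P$.} Set
\[
\tY=PYP+P^\perp YP^\perp=Y+(P-P^\perp)[Y,P].
\]
Then $\tY^\alpha=Y^\alpha+\sum_\beta T_{\alpha\beta}Y^\beta$, where $\beta$ runs over the proper subwords of $\alpha$. Each $T_{\alpha\beta}$ is a finite sum of operators $h\mapsto a\br{a',h}$ with $a,a'\in\cS$. These operators are bounded for all the weighted $L^2$ norms that we use. For the weight $1/\nu_\ep$ the bound is uniform in $\ep$, since $\|a\|_{1/\nu_\ep}\lesssim\ep^{1/2}$ and $\|a'\|_{\nu_\ep}\lesssim\ep^{-1/2}$ for each $x$. In particular, the $\tY^\alpha$ and the $Y^\alpha$ define equivalent Sobolev norms.

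Let $r=g-g^0$. On $[0,t]$, put
\[
\sN_\alpha(t)=\sN(\tY^\alpha r,Y^\alpha V),\qquad\mathbf N(t)=\sum_{|\alpha|\le10}\sN_\alpha(t).
\]
Here $Y^\alpha V=0$ if $\alpha$ contains a field $Z_m$. After integration by parts in $\xi$, the difference $\br{b,\tY^\alpha r}-Y^\alpha\br{b,g}$ is a fixed smooth function plus a sum of moments $\br{a,\partial_x^\beta r}$ with $a\in\cS$ and $|\beta|\le9$. Thus
\begin{equation}\label{momcomm}
\|\br{b,\tY^\alpha r}-Y^\alpha\br{b,g}\|_{H^1}\lesssim1+\|r\|_{H^{10}} .
\end{equation}
The second equation of \eqref{P} bounds $\|\partial_tV\|_{H^9}$ by $C(1+\mathbf N)+C_A\ep$. By \eqref{nl1}, $|Y^\alpha\cN|\le C_A\br k^{-5}$ for $|\alpha|\le5$. Hence Lemma \ref{point}, \eqref{growth} and \eqref{momcomm} give, on every interval $[0,t]$,
\begin{equation}\label{MN}
\mathsf M(g,V)\lesssim1+\mathbf N(t).
\end{equation}

~\\
{\bf The differentiated system.} Let $|\alpha|\le10$. The pair $(\tY^\alpha r,Y^\alpha V)$ has bounded initial data and solves \eqref{linsys}. The source in the first equation is
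\begin{multline*}
-\ep^{-1}[\tY^\alpha,L]r-[\tY^\alpha,\sT_U]g+\tY^\alpha\cN\\
+\Big(\tY^\alpha(b\cdot D_tV+b'\cdot V)-b\cdot D_tY^\alpha V-\sT_U\tY^\alpha g^0\Big).
\end{multline*}
We call a term {\em admissible} if its contribution to $\mathsf R$ on $[0,t]$ is at most
\[
C\big(1+\|\mathbf N\|_{L^2(0,t)}\big)+C_A\ep^{1/4}\big(1+\mathbf N(t)\big).
\]

(i) Since $\tY^\alpha$ commutes with $P$, we have $[\tY^\alpha,L]=P^\perp[\tY^\alpha,L]P^\perp$. By Lemma \ref{lin}(b),
\[
\|\ep^{-1}[\tY^\alpha,L]r\|_*\lesssim\ep^{-1/2}\sum_{\beta\prec\alpha}\big\|\|P^\perp\tY^\beta r\|_\nu\big\|_{L^2_t}\le\sum_{\beta\prec\alpha}\sN_\beta .
\]

(ii) The commutator $[Y^\alpha,\sT_U]g$ is a sum of terms $(Y^\beta\tau)Y^{\beta'}g$ with $|\beta|,|\beta'|\le10$ and $|\beta|+|\beta'|\le11$. If $|\beta|\le7$, then $|Y^\beta\tau|\lesssim\br k^3$, and the term is admissible by \eqref{growth}. The same is true for any $\beta$ if $\tau$ is replaced by its value $\bar\tau$ for $U=\bar U$.

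If $|\beta|\ge8$, then $|Y^{\beta'}g|\le\varpi\tri g$. Moreover $\sup_\xi\br k^{-3}|Y^\beta(\tau-\bar\tau)|$ has $L^2_x$ norm at most $C_A\ep$, apart from the terms in which ten derivatives fall on $\nabla_{t,x}\tilde V$. By \eqref{MN}, we are left with
\[
\big(\ep\,\tau^1Y^{\beta'}g\big)\cdot\nabla_{t,x}\partial_x^\beta\tilde V,\qquad|\beta|=10,\quad|\beta'|\le1 .
\]
These are the terms that lose a derivative. The first factor and its derivatives up to order two are $O(\ep\br k^3\varpi\tri g)$. So these terms have the form $\sum\psi_i\zeta_i$ allowed in Proposition \ref{core}, with
\[
\ep^{1/2}\sum\|\zeta_i\|_-\lesssim\ep^{1/4}A\sup_t\tri g ,
\]
and they are admissible. So are the terms $[T_{\alpha\beta}Y^\beta,\sT_U]g$, since there $|\beta|\le9$ and no time derivative falls on $g$.

(iii) In $\tY^\alpha(\ep a_1[\tilde V,D_t\tilde V]+\ep a_2[\tilde V,\tilde V])$, the term with ten derivatives on $D_t\tilde V$ has the form $\sum\psi_i\zeta_i$, with $\ep^{1/2}\sum\|\zeta_i\|_-\le C_A\ep^{1/4}$. The other terms have $L^2$ norm at most $C_A\ep$.

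Next, $P\tY^\alpha\cN_c=0$. The scalar factors in $\cN_c$ are bounded by $C_A$ in $H^{10}(\TT^3)$, and can be moved inside the arguments of $L$ and $\Gamma$. These arguments are then bounded by $C_A$ in $\sup_t\tri\cdot$ and in $L^2_tH^{10}_{1+\nu}$. Lemma \ref{lin}(b) and \eqref{nl3} give $\|\tY^\alpha\cN_c\|_*\le C_A\ep^{1/3}$.

(iv) By Lemma \ref{corr}, the last bracket in the source has $L^2$ norm at most $C(1+\|V\|_{H^{10}}+\|\partial_tV\|_{H^9})$. It is admissible.

(v) In the second equation, $\zeta'=-\ep\cJ Y^\alpha\cN'$, and $\|S'\|\lesssim1+\|V\|_{H^{10}}+\|r\|_{H^{10}}$ by \eqref{momcomm}. Moser's estimate in $H^{21/2}(\TT^3)$ gives $\|\zeta'\|_-\le C_A\ep^{3/4}$. Both terms are admissible.

Proposition \ref{core} and induction along $\prec$ now yield
\[
\mathbf N(t)\le C\big(1+\|\mathbf N\|_{L^2(0,t)}\big)+C_A\ep^{1/4}\big(1+\mathbf N(t)\big).
\]
For small $\ep$, Gronwall's lemma and \eqref{MN} give
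\begin{equation}\label{final}
\mathbf N(T)+\mathsf M(g,V)\le C_1,
\end{equation}
with $C_1$ independent of $A$. We choose $A=C_1$.

~\\
{\bf Contraction.} Let $(g_m,V_m)=\mathfrak F(\tilde g_m,\tilde V_m)$ for $m=1,2$, and put $D=\sN(\tilde g_1-\tilde g_2,\tilde V_1-\tilde V_2)$. The difference of the images solves \eqref{linsys} with $U=U_1$ and zero data. Its sources are the following.
\begin{itemize}
\item The terms $b'\cdot(V_1-V_2)$ and $\mathcal B(V_1-V_2)$, which are handled by Gronwall's lemma.
\item The term $(\sT_{U_2}-\sT_{U_1})g_2$ and the differences of the terms containing $a_1,a_2$. As in (ii), their parts containing $\nabla_{t,x}(\tilde V_1-\tilde V_2)$ have the form $\sum\psi_i\zeta_i$ and contribute $C_A\ep^{1/4}D$ to $\mathsf R$. The rest contributes $C_A\ep D$.
\item The difference of the terms $\cN_c$. It is annihilated by $P$, and contributes $C_A\ep^{1/3}D$ by \eqref{nl2} and Lemma \ref{lin}(b).
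\item The difference of the terms $\ep\cJ\cN'$, which contributes $C_A\ep^{1/2}D$.
\end{itemize}
Hence $\sN(g_1-g_2,V_1-V_2)\le C_A\ep^{1/4}D\le D/2$ for small $\ep$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

{\bf Existence and convergence.} Iterate $\mathfrak F$, starting from $(0,0)$. By Proposition \ref{iter} and interpolation, the iterates converge in $C([0,T];H^9)$ to a pair $(g,V)$ with zero initial data, $\curl\vec V=0$, and
\[
\sup_t\big(\tri g+\|V\|_{H^{10}}\big)\le A .
\]
By \eqref{sob}, the convergence holds with first derivatives in $(x,\xi)$, locally uniformly for $\xi\ne0$. The collision integrals converge by dominated convergence, and the time derivatives converge by the equations. So $(g,V)$ is a classical solution of \eqref{P}. By Lemma \ref{pert}, the formulas \eqref{ansatz} define a classical solution of \eqref{K} with the required data, and \eqref{main1} holds. In the original variable $p$, we have, for some $c_0>0$,
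\[
|M_U-M_{\bar U}|\lesssim\ep\,|p|^{-1}e^{-2c_0|p|^2},\qquad|\ep\vartheta\mu g|\lesssim\frac\ep{\ep+|p|}\,|p|^{-1}e^{-2c_0|p|^2}.
\]
This proves \eqref{main2}.

~\\
{\bf Positivity.} Here $\ep$ is fixed, and constants may depend on it. The function $h=\br k^8f/\mu$ is bounded. Let $m(t)=\sup_{x,\xi}\max(-h,0)$, so that $m(0)=0$. By \eqref{Q},
\[
\cT_Uh+ah=\ep^{-1}\gamma(n)\br k^8\mu^{-1}\big(B_0(f,f)+2B_1(1+f,f)\big),
\]
where
\[
a=\ep^{-1}\gamma(n)\big(B_0(1,1)+\Lambda[f]\big)+O(\br k^3)\ge c_0\br k^4-C
\]
by Lemma \ref{cancel}. A negative contribution to the right side contains the negative part of $f$ as a factor. Cancelling the exponentials as in \eqref{Gamma}, and using $j\hat\mu\br k^{-8}\lesssim\br k^{-7}$, we see that the right side is at least $-C\br k\,m(t)$. Since $\br ke^{-c_0\br k^4s}\le Cs^{-1/4}$, integration along characteristics gives
\[
m(t)\le C\int_0^t(t-s)^{-1/4}m(s)\,ds .
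\]
Hence $m=0$ and $f\ge0$. The theorem is proved.\qed

\begin{remark}
The bound \eqref{final} passes to the limit and gives $\|P^\perp g-g^0\|_{L^2(0,T;H^{10}_\nu)}\lesssim\ep^{1/2}$. Thus the non-equilibrium part $\ep P^\perp g$ of the solution agrees in this norm, up to $O(\ep^{3/2})$, with the first Chapman--Enskog term $\ep L^{-1}S^0$.
\end{remark}

\end{document}
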